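# A 1.8-approximation for Nash social welfare with submodular valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm that, using only value queries, finds an allocation whose Nash social welfare is at least $\mathrm{OPT}/1.8$ for arbitrary monotone submodular valuations. The best previous ratio was $3.56+\varepsilon$, and every ratio below $e/(e-1)\approx1.582$ is NP-hard to achieve. The proof is self-contained and needs no computer-assisted case analysis.

## 1. Introduction

A *valuation* is a monotone submodular set function that vanishes on the empty set. We are given a set $N$ of $n$ agents, a set $M$ of $m$ items, and value oracles for valuations $v_i:2^M\to\mathbb Q_{\ge0}$. The goal is a partition $S=(S_i)_{i\in N}$ of $M$ that maximizes the Nash social welfare

$$\mathrm{NSW}(S)=\Big(\prod_{i\in N}v_i(S_i)\Big)^{1/n}.$$

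We write $\mathrm{OPT}$ for the maximum.

### Previous results

Li and Vondrák [1] showed how to estimate the number $\mathrm{OPT}$ within a factor $e^3/(e-1)^2\approx6.8$ for coverage functions, sums of weighted matroid rank functions, and sums of matching valuations with a matroid constraint (Rado valuations). Their method does not find a corresponding allocation in polynomial time. Garg, Husić and Végh [2] gave a constant-factor algorithm for Rado valuations.

For general submodular valuations, the successive best ratios are as follows.

| Reference | Ratio |
|---|---|
| Garg, Kulkarni and Kulkarni [3] | $O(n\log n)$ |
| Li and Vondrák [4] | $380$ |
| Garg, Husić, Li, Végh and Vondrák [5] | $4+\varepsilon$ |
| Bei, Feng, Hu, Li and Zhang [6] | $3.56+\varepsilon$ |
| **This paper** | $\mathbf{1.8}$ |

The algorithm of [6] also allows agents to have unequal weights, and that paper bounds the integrality gap of the configuration LP by $3.45$. See [7] for a recent account of the literature. It is NP-hard to achieve any constant ratio below $e/(e-1)$ [3]. For additive valuations, the best ratio known is slightly below $e^{1/e}\approx 1.445$ [8, 9].

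### The new result

**Theorem 1.** *There is a randomized algorithm that, given value oracles for monotone submodular valuations and $\eta\in(0,1)$, returns with probability at least $1-\eta$ an allocation $S$ with*

$$\mathrm{NSW}(S)\ge \mathrm{OPT}/1.8 .$$

*Its running time is polynomial in $n$, $m$, $\log(1/\eta)$ and the bit length of the oracle's answers.*

The theorem covers all the submodular classes in [1], and its ratio is within a factor $1.14$ of the hardness bound. As in [1], agents have equal weights. We make no claim about the weighted problem.

### Method and credits

Let $x$ be any fractional allocation and let $x^*$ be the incidence vector of an optimal allocation. From $x$ we compute an allocation $S$ and a vector $g$ with entries in $[0,1]$ such that, up to a small error,

$$n\ln \mathrm{OPT}\le n\ln\mathrm{NSW}(S)+cn+\langle g,x^*-x\rangle,\qquad c=0.5865\ldots$$

Online gradient ascent [10] then makes the last term negligible in some iteration. There are three ingredients.

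1. **A proxy for each valuation** (Section 3). It treats small items through the multilinear extension and treats larger items increasingly additively. It is large enough to certify an upper bound on $\mathrm{OPT}$. At points with one fractional coordinate, it also guarantees a good expected *logarithm* of the true value.
2. **A rounding procedure** (Section 4). It preserves an agent's proxy until she has at most one fractional item. From then on it accounts for her expected logarithmic value directly.
3. **An auction** (Section 5). It modifies $x$ and rescales the agents until all proxies are nearly $1$.

The proxy, its analysis, and the way these parts are combined are the contributions of this paper. The cycle step in the rounding is the submodular cycle cancellation of Chekuri, Kulkarni, Mehta and Vondrák [11], who used it to obtain a $5$-approximation. It builds on pipage rounding [12, 13]. The auction is modeled on the spending-restricted equilibria of Cole and Gkatzelis [14] and on Bertsekas's auction algorithm [15]. Rematching large items at the end goes back to [3]. The vector $g$ is the non-oblivious gradient of Filmus and Ward [16], in the continuous form of Zhang, Deng, Chen, Hu and Yang [17]. We prove everything that we use from these works.

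## 2. Preliminaries

We write $f(k)$ for $f(\{k\})$, and $A+k$ and $A-k$ for adding and removing an element. Fix

$$\rho=\frac e{e-1},\qquad t=0.88,\qquad c=\ln\frac\rho t=0.58650\ldots,\qquad \delta=\frac1{10^5n^2m},\qquad\gamma=1+\delta .$$

We use the numerical facts

$$\frac\rho e=\frac1{e-1}=0.58197\ldots<c,\qquad ec<\frac53,\qquad c+0.001<\ln1.8=0.58778\ldots\tag{1}$$

An *estimate* of a number is a rational within $\delta$ of it. Section 7 explains how estimates are computed.

The multilinear extension of a set function $f$ on $E$ is $F(\xi)=\mathbb E f(R)$, where $R$ contains each $k\in E$ independently with probability $\xi_k$. If $f$ is a valuation, then

$$\partial_kF(\xi)=\mathbb E[f(R+k)-f(R-k)]\in[0,f(k)],$$

and all mixed second derivatives of $F$ are nonpositive.

**Lemma 2** (cf. [16, 17]). *Let $f$ be a valuation on $E$, let $w\in[0,1]^E$, and put $g_k=\int_0^1e^{s-1}\partial_kF(sw)\,ds$. Then $0\le g_k\le f(k)/\rho$, and for every $O\subseteq E$,*

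$$f(O)/\rho\le F(w)+\langle g,\mathbf 1_O-w\rangle .$$

*Proof.* The bounds on $g_k$ follow from $\int_0^1e^{s-1}ds=1/\rho$. For every $R$ we have $f(O)\le f(R)+\sum_{k\in O}(f(R+k)-f(R-k))$. Hence $f(O)\le F(sw)+\sum_{k\in O}\partial_kF(sw)$. Integrating against $e^{s-1}$ gives

$$f(O)/\rho\le\int_0^1e^{s-1}F(sw)\,ds+\langle g,\mathbf 1_O\rangle .$$

By integration by parts, the integral equals $F(w)-\langle g,w\rangle$. ∎

## 3. The proxy

For $b\in[0,\rho]$ define

$$\theta(b)=\begin{cases}0,&b\le t,\\ \ln(b/t)/c,&b\ge t,\end{cases}\qquad\quad \psi(b)=(1-\theta(b))\,b+\frac{\theta(b)\,b}{\rho}=b\Big(1-\frac{\theta(b)}e\Big).$$

The function $\theta$ increases from $0$ to $\theta(\rho)=1$.

Call a valuation $f$ on $E$ *bounded* if $b_k:=f(k)\le\rho$ for all $k\in E$. With $\theta_k=\theta(b_k)$, its *proxy* is

$$G(\xi)=F\big(((1-\theta_k)\xi_k)_{k\in E}\big)+\frac1\rho\sum_{k\in E}\theta_kb_k\xi_k,\qquad \xi\in[0,1]^E.\tag{2}$$

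The proxy is multilinear, its mixed second derivatives are nonpositive, and $0\le\partial_kG\le\psi(b_k)$.

For $b\le t$ we have $\psi(b)=b$. For $b\in[t,\rho]$ we claim that

$$t\le\psi(b)\le1\qquad\text{and}\qquad\psi(b)\le t+\tfrac25\,t\ln(b/t).\tag{3}$$

Put $\ell=\ln(b/t)\in[0,c]$, so that $\psi=te^\ell(1-\frac{\ell}{ec})$. Its first two derivatives in $\ell$ are $te^\ell(1-\frac{\ell+1}{ec})$ and $te^\ell(1-\frac{\ell+2}{ec})$. By (1), the first is nonnegative and the second is negative. The first is at most $\frac25t$ at $\ell=0$. Since $\psi(t)=t$ and $\psi(\rho)=1$, this proves (3). In particular, $0\le\partial_kG\le1$ for every $k$.

The next lemma contains the rest of the numerical work.

**Lemma 3.** *Let $0<a<t$ and $\kappa=(1-a)/\ln(t/a)$. Then:*

*(a) $a\le c\kappa$.*

*(b) $a+\psi(b)-1\le\kappa\ln\dfrac{a+b}t$ for every $b\in[t,\rho]$.*

*Proof.* (a) We have $a\ln(t/a)+ac=a\ln(\rho/a)\le\rho/e<c$. Rearranging gives the claim.

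(b) Put $\ell=\ln(b/t)$ and $a_0=1-t=0.12$. Note that $\ln(t/a_0)=\ln(22/3)<2$.

*Case $a\le a_0$.* The function $a\ln(t/a)$ increases on $(0,a_0]$, so $\kappa/a\ge t/(2a_0)>3$. By (3), $0\le\psi(b)-t\le a_0$. Therefore

$$a+\psi(b)-1=(\psi(b)-t)-(a_0-a)\le\frac a{a_0}(\psi(b)-t)\le\frac{2t}{5a_0}\,a\ell\le3a\ell\le\kappa\ell .$$

This suffices because $\ell\le\ln((a+b)/t)$.

*Case $a\ge a_0$.* We first treat $b=t$. Since $\kappa\ln(t/a)=1-a$, the claim for $b=t$ is equivalent to

$$H(a):=(1-a)\ln(1+t/a)-t\ln(t/a)\ge0 .$$

With $r=1+t/a\ge2$, differentiation gives

$$(a+t)^2H''(a)=tr+(1-t)r^2-(1+t)\ge3(1-t)>0 .$$

So $H$ is convex on $(0,t]$. From $\ln3.2=1.16315\ldots$ and $\ln2.2=0.78845\ldots$ we get

$$H(0.4)=0.6\ln3.2-0.88\ln2.2>0.004,\qquad H'(0.4)=1.16875-\ln3.2\in(0,\,0.006).$$

The tangent at $0.4$ gives $H(a)\ge0.004-0.4\cdot0.006>0$. This proves (b) for $b=t$.

Next, $\kappa\ge\frac25(a+t)$. Indeed, the function $\frac25(a+t)\ln(t/a)-(1-a)$ is convex on $[a_0,t]$ and negative at both endpoints. Also, $\frac{a+b}{a+t}$ is the average of $1$ and $b/t$ with weights $\frac a{a+t}$ and $\frac t{a+t}$. Concavity of the logarithm and (3) now give

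$$\kappa\ln\frac{a+b}{a+t}\ge\kappa\,\frac t{a+t}\,\ell\ge\tfrac25t\ell\ge\psi(b)-t .$$

Adding this to the inequality for $b=t$ completes the proof. ∎

**Lemma 4.** *Let $f$ be a bounded valuation, let $A\subseteq E$ and $k\in E\setminus A$, and put*

$$a=f(A),\qquad u=f(A+k),\qquad d=G(\mathbf 1_{A+k})-G(\mathbf 1_A).$$

*Suppose $a<t$. Then $G(\mathbf 1_A)=a$. If also $a+d>1$, then $\lambda=(1-a)/d$ satisfies*

$$(1-\lambda)\ln a+\lambda\ln\min\{u,\rho\}\ge\ln t .$$

*Proof.* Every element of $A$ has singleton value below $t$, so its $\theta$-value is $0$. Thus $G(\mathbf 1_A)=a$. With $b=f(k)$ and $\theta=\theta(b)$, we also have

$$d=(1-\theta)(u-a)+\theta b/\rho\le1 .$$

Assume $a+d>1$, so that $a>0$, and let $\kappa$ be as in Lemma 3. The desired inequality says $d\le\kappa\ln(\min\{u,\rho\}/a)$. Equivalently,

$$a+d-1\le\kappa\ln\frac{\min\{u,\rho\}}t .$$

If $u\ge\rho$, this follows from $a+d-1\le a\le c\kappa$. It therefore suffices to prove

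$$a+(1-\theta)(u-a)+\theta b/\rho-1\le\kappa\ln(u/t).\tag{4}$$

For fixed $a$ and $b$, the left side is affine in $u$ and the right side is concave. So it is enough to check (4) at the endpoints of an interval containing $u$.

If $b\ge t$, use $u\in[b,a+b]$. At $u=a+b$, inequality (4) is Lemma 3(b). At $u=b$, its left side is

$$\psi(b)-1+\theta a\le\theta a\le\theta c\kappa=\kappa\ln(b/t).$$

If $b<t$, then $\theta=0$ and $u=a+d\in[1,a+t]$. Now (4) reads $u-1\le\kappa\ln(u/t)$. This is clear at $u=1$. At $u=a+t$ it is Lemma 3(b) with $b=t$. ∎

We need a version that tolerates small errors. For a bounded valuation $f$, define

$$U(A)=\max\big\{-n,\ \ln\min\{1,f(A)/\rho\}\big\}\in[-n,0],$$

where $\ln0=-\infty$. Let $\Phi$ be the multilinear extension of $U$.

**Corollary 5.** *Let $0\le\zeta\le0.02$. If $\xi\in[0,1]^E$ has at most one fractional coordinate and $G(\xi)\ge1-\zeta$, then $\Phi(\xi)\ge-c-10n\zeta$.*

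*Proof.* Since $\xi\ne0$, we can write $\xi=\mathbf 1_A+\lambda\mathbf 1_k$ with $k\notin A$ and $0<\lambda\le1$. Then $\Phi(\xi)=(1-\lambda)U(A)+\lambda U(A+k)$. Define $a,u,d$ as in Lemma 4. If $a\ge t$, both values of $U$ are at least $-c$ and we are done.

Suppose $a<t$. Then $a+\lambda d\ge1-\zeta$, so $d\ge0.1$. Hence $\lambda\ge\lambda^*-10\zeta$, where $\lambda^*=\min\{1,(1-a)/d\}$. We claim that

$$(1-\lambda^*)U(A)+\lambda^*U(A+k)\ge-c .$$

If $a+d>1$, this follows from Lemma 4. Otherwise $\lambda^*=1$ and we need $u\ge t$. This holds because either $f(k)\ge t$, or $\theta_k=0$ and $u=a+d\ge1-\zeta$.

Finally, $0\le U(A+k)-U(A)\le n$, so replacing $\lambda^*$ by $\lambda$ loses at most $10n\zeta$. ∎

## 4. Rounding

Consider a bipartite multigraph between $N$ and $M$ with at most $2nm$ edges. Let $E_i$ be the set of edges at agent $i$. Suppose each agent has a bounded valuation $f_i$ on $E_i$, with associated functions $G_i,U_i,\Phi_i$.

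A *fractional assignment* $\xi$ gives each edge a nonnegative mass, with total mass exactly $1$ at every item. We write $\xi_i$ for its restriction to $E_i$.

**Proposition 6.** *Given a fractional assignment with $G_i(\xi_i)\ge1-2\delta$ for all $i$, we can find in polynomial time an integral assignment, with edge sets $A_i\subseteq E_i$, such that*

$$\sum_i\ln\min\{1,f_i(A_i)/\rho\}\ge-cn-64n^3m\delta .$$

*Proof.* Call an edge *fractional* if its mass lies in $(0,1)$. Call an agent *passive* if she has at most one fractional edge, and *active* otherwise. We change only fractional edges, so passive agents stay passive.

Suppose some edge is fractional. No item has exactly one fractional edge. Hence the fractional edges contain one of the following:

- a simple cycle $j_0,i_1,j_1,\dots,i_q,j_q=j_0$, possibly consisting of two parallel edges;
- a simple path $i_0,j_0,i_1,\dots,i_q,j_q,i_{q+1}$ between two distinct passive agents, with $q\ge0$.

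In both cases $i_1,\dots,i_q$ are distinct active agents. Let $k_l$ be the edge from $j_{l-1}$ to $i_l$, and let $k'_l$ be the edge from $i_l$ to $j_l$.

For $1\le l\le q$, take estimates $\pi_l,\pi'_l\in[\delta,1]$ of the partial derivatives of $G_{i_l}$ with respect to $k_l$ and $k'_l$. Put

$$\sigma_0=1,\qquad\sigma_l=\sigma_{l-1}\pi_l/\pi'_l .$$

For a cycle, reversing the orientation replaces $\sigma_q$ by $1/\sigma_q$. Choose the orientation with $\sigma_q\ge1$, and then reset $\sigma_q$ to $1$.

Define a direction $\Delta$ with entry $+\sigma_{l-1}$ on each edge $k_l$, entry $-\sigma_l$ on each edge $k'_l$, and zero elsewhere. It preserves the total mass at every item. Moreover,

$$\pi_l\Delta_{k_l}+\pi'_l\Delta_{k'_l}\ge0\qquad(1\le l\le q).\tag{5}$$

For a path, (5) holds with equality, so it also holds for $-\Delta$. The sum $\Phi_{i_0}+\Phi_{i_{q+1}}$ is an affine function of the masses of the two end edges. Estimate its two coefficients, and choose the sign of $\Delta$ so that the estimated change of this sum is nonnegative.

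Now move along $\Delta$ until some edge becomes integral. Repeat this step until no edge is fractional. There are at most $2nm$ steps.

*Active agents.* In one step, an affected active agent gains mass $\alpha\in[0,1]$ on one edge $k$ and loses mass $\beta\in[0,1]$ on another edge $k'$. By multilinearity, her proxy changes by

$$\alpha\,\partial_kG_i-\beta\,\partial_{k'}G_i-\alpha\beta\,\partial_k\partial_{k'}G_i\ \ge\ \alpha\,\partial_kG_i-\beta\,\partial_{k'}G_i\ \ge\ -2\delta,$$

where the last inequality uses (5). So at the first moment an agent is passive, her proxy is at least $1-2\delta-4nm\delta\ge1-6nm\delta$. By Corollary 5, at that moment

$$\Phi_i\ge-c-60n^2m\delta .$$

*Passive agents.* A cycle step does not affect agents who are already passive. A path step decreases the sum of their values $\Phi_i$ by at most $2\delta$.

At the end every agent is passive and $\Phi_i=U_i(A_i)$. Therefore

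$$\sum_iU_i(A_i)\ge-cn-60n^3m\delta-4nm\delta\ge-cn-64n^3m\delta>-n .$$

Every $U_i(A_i)$ is nonpositive, so none of them equals $-n$. Hence $U_i(A_i)=\ln\min\{1,f_i(A_i)/\rho\}$ for all $i$. ∎

## 5. An auction that balances the proxies

By subadditivity, $\mathrm{OPT}>0$ exactly when there is an injection $\mu:N\to M$ with $v_i(\mu(i))>0$ for all $i$. We test this by bipartite matching, and return any allocation if the test fails. From now on, fix such a $\mu$.

Scaling a valuation does not affect approximation ratios, so assume $\sum_jv_i(j)=1/4$ for every $i$. The number $B=-\sum_i\ln v_i(\mu(i))$ is then positive and polynomially bounded in the input size. Let

$$X=\Big\{x\in\mathbb R_{\ge0}^{N\times M}:\ \sum_ix_{ij}=1\text{ for all }j\Big\}.$$

Throughout Sections 5 and 6, $x$ is an arbitrary rational point of $X$.

### The state

Divide each item into $1/\delta$ *pieces* of mass $\delta$. Each piece has a price, and is either unsold or owned by one agent. Each agent has a *level* $h_i$. Initially all pieces are unsold, and all prices and levels equal $1$.

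Let $y_{ij}$ be the mass of item $j$ owned by agent $i$, and let $p_j$ be the lowest price of a piece of $j$. Put

$$Y_i=\sum_jy_{ij},\qquad z_j=\sum_iy_{ij},\qquad L=\{j:z_j=1\},\qquad J=M\setminus L,$$

$$D=\sum_i\ln h_i+\sum_j\ln p_j .$$

The state defines a multigraph and a fractional assignment in which the unsold mass is shared according to $x$. Agent $i$ has

- an *ordinary* edge of mass $(1-z_j)x_{ij}$ to each $j\in J$;
- a *bought* edge of mass $y_{ij}$ to each $j$ with $y_{ij}>0$.

The total mass at each item is $1$. For $A\subseteq E_i$, let $A^{\circ}$ be the set of items reached by ordinary edges of $A$, and define the valuation

$$f_i(A)=\rho\,\frac{v_i(A^\circ)}{h_i}+\rho\cdot\#\{\text{bought edges in }A\}.$$

Lemma 7 will show that $v_i(j)\le h_i$ for $j\in J$, so $f_i$ is bounded.

Let $Q_i$ be the value of the proxy of $f_i$ at this assignment. To write it out, let $F_i$ be the multilinear extension of $\rho v_i/h_i$ restricted to $J$. For $j\in J$ put

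$$b_{ij}=\rho v_i(j)/h_i,\qquad\theta_{ij}=\theta(b_{ij}),\qquad w_{ij}=(1-\theta_{ij})(1-z_j)x_{ij}.$$

A bought edge has singleton value $\rho$ and $\theta$-value $1$. So (2) gives

$$Q_i=Y_i+F_i(w_i)+\frac1\rho\sum_{j\in J}\theta_{ij}b_{ij}(1-z_j)x_{ij}.\tag{6}$$

### The procedure

Estimate all the $Q_i$. If every estimate is at least $1-\delta$, stop. Otherwise choose an agent $i$ whose estimate is below $1-\delta$, perform one of the following steps, and repeat.

- **Buy.** If some item $j$ has $v_i(j)>h_ip_j/\gamma$, give agent $i$ a cheapest piece of $j$ and multiply the price of that piece by $\gamma$. The piece may have been unsold or owned by any agent, including $i$.
- **Lower.** If there is no such item, replace $h_i$ by $h_i/\gamma$.

**Lemma 7.** *The following hold throughout the auction.*

1. *$p_j=1$ for $j\in J$, and $p_j>1$ for $j\in L$.*
2. *$v_i(j)\le h_ip_j$ for all $i,j$.*
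3. *If $y_{ij}>0$, then $v_i(j)\ge h_ip_j/\gamma^2$.*
4. *$Y_i\le1$ and $Q_i\le1+3m\delta$ for all $i$.*

*The auction stops after polynomially many steps, and then $Q_i\ge1-2\delta$ for all $i$.*

*Proof.* Unsold pieces have price $1$, and sold pieces have price above $1$. This gives part 1.

Part 2 holds initially, and prices only increase. A level $h_i$ is lowered only when $v_i(j)\le h_ip_j/\gamma$ for all $j$, so part 2 is preserved.

When $i$ buys a piece of $j$, its new price $p$ satisfies

$$h_ip\le\gamma^2v_i(j).\tag{7}$$

This remains true until the piece is bought again, because $h_i$ only decreases. Since $p_j\le p$, part 3 follows.

For part 4, initially $Y_i=0$ and $Q_i\le\sum_jb_{ij}=\rho/4$. A chosen agent has $Y_i\le Q_i<1$. As $Y_i$ is a multiple of $\delta$, she has $Y_i\le1-\delta$. So $Y_i\le1$ is preserved.

A purchase increases the buyer's $Y_i$ by at most $\delta$. It increases no other agent's bought mass and no ordinary mass. Thus the buyer ends with $Q_i\le1+\delta$, and no other proxy value increases.

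Lowering $h_i$ affects only $Q_i$. It multiplies $F_i$ and each $b_{ij}$ by $\gamma$. It increases each $\theta_{ij}$ by an amount between $0$ and $(\ln\gamma)/c\le2\delta$, so $w_i$ does not increase. The new values $b_{ij}$ are at most $\rho$ by parts 1 and 2. By (6), the new proxy value is at most $\gamma Q_i+2m\delta\le1+3m\delta$. This proves part 4.

It remains to bound the number of steps. Applying part 2 to the pairs $(i,\mu(i))$ and using $p_j\ge1$ gives $D\ge-B$. Since $\gamma^2v_i(j)\le1$, inequality (7) shows that a piece owned by $i$ has price at most $1/h_i$. With part 1, this gives

$$\sum_j\ln p_j=\sum_{i,j}y_{ij}\ln p_j\le\sum_iY_i\ln(1/h_i).$$

Combining the two inequalities,

$$\sum_i(1-Y_i)\ln(1/h_i)\le B .$$

All terms on the left are nonnegative, and a chosen agent has $1-Y_i\ge\delta$. So a chosen agent has $1/h_i\le e^{B/\delta}$. Consequently, all reciprocals of levels and all prices stay at most $\gamma e^{B/\delta}$.

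Each step multiplies one of these $n+m/\delta$ numbers by $\gamma$. Hence there are $O((n+m/\delta)B/\delta^2)$ steps. The stopping rule gives $Q_i\ge1-2\delta$. ∎

## 6. Comparing the allocation and the optimum with $D$

In this section all quantities refer to the final state of the auction.

**Lemma 8.** *We can find in polynomial time an allocation $S$ with*

$$\sum_i\ln v_i(S_i)\ge D-cn-66n^3m\delta .$$

*Proof.* Apply Proposition 6 to the assignment defined by the auction, obtaining edge sets $A_i$. Put $u_i=\min\{1,f_i(A_i)/\rho\}$. Give each item of $J$ to the agent to whom the rounding assigns it. We reassign the items of $L$ as follows.

Consider the bipartite graph of bought edges between $N$ and $L$. Each item of $L$ has total $y$-mass $1$, and each agent has total $y$-mass at most $1$. By Hall's theorem, this graph has a matching that covers $L$.

Let $N_1$ be the set of agents $i$ for which $A_i$ contains an edge to $L$. All such edges are bought. Choosing one for each $i\in N_1$ gives a matching that covers $N_1$. Enlarge it to a maximum matching by augmenting paths. Augmentation keeps matched vertices matched, so the resulting matching covers both $N_1$ and $L$. Allocate $L$ according to this matching. This defines $S$.

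If agent $i$ is matched to $j\in L$, then Lemma 7(3) gives

$$v_i(S_i)\ge\gamma^{-2}h_ip_j\ge\gamma^{-2}h_ip_ju_i .$$

If $i$ is unmatched, then all edges of $A_i$ lead to $J$, and she keeps these items. If one of these edges is bought, then $v_i(S_i)\ge\gamma^{-2}h_i$ by Lemma 7(3). Otherwise $v_i(S_i)=h_if_i(A_i)/\rho$. In both cases $v_i(S_i)\ge\gamma^{-2}h_iu_i$.

Each item of $L$ is matched exactly once, and $p_j=1$ outside $L$. Taking logarithms and summing gives

$$\sum_i\ln v_i(S_i)\ge D+\sum_i\ln u_i-2n\delta .$$

Proposition 6 now gives the claim. ∎

Fix an optimal partition $(O_i)_{i\in N}$, with incidence vector $x^*\in X$. Define

$$g_{ij}=\int_0^1e^{s-1}\partial_jF_i(sw_i)\,ds\quad(j\in J),\qquad g_{ij}=0\quad(j\in L).\tag{8}$$

By Lemma 2, $0\le g_{ij}\le b_{ij}/\rho\le1$ for $j\in J$. The vector $g$ depends only on $x$ and the state of the auction.

**Lemma 9.** $\displaystyle\ n\ln\mathrm{OPT}\le D+3nm\delta+\langle g,x^*-x\rangle .$

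*Proof.* Put $s_i=|O_i\cap L|+v_i(O_i\cap J)/h_i$. Subadditivity, Lemma 7(2) and $p_j\ge1$ give

$$v_i(O_i)\le v_i(O_i\cap J)+\sum_{j\in O_i\cap L}h_ip_j\le h_i\,s_i\prod_{j\in O_i}p_j .$$

Using $\ln s_i\le s_i-1$, we obtain

$$n\ln\mathrm{OPT}\le D+\sum_is_i-n.\tag{9}$$

Apply Lemma 2 to the valuation $\rho v_i/h_i$ on $J$, at the point $w_i$. This gives

$$\frac{v_i(O_i\cap J)}{h_i}\le F_i(w_i)+\sum_{j\in J}g_{ij}(x_{ij}-w_{ij})+\langle g_i,x_i^*-x_i\rangle .$$

Here $x_{ij}-w_{ij}=z_jx_{ij}+\theta_{ij}(1-z_j)x_{ij}$. Bound $g_{ij}$ by $1$ on the first summand and by $b_{ij}/\rho$ on the second. Comparing with (6) yields

$$\frac{v_i(O_i\cap J)}{h_i}\le Q_i-Y_i+\sum_{j\in J}z_jx_{ij}+\langle g_i,x_i^*-x_i\rangle .$$

Now sum over $i$. We have $\sum_ix_{ij}=1$, $\ \sum_i|O_i\cap L|=|L|$, and $\sum_iY_i=|L|+\sum_{j\in J}z_j$. Therefore

$$\sum_is_i\le\sum_iQ_i+\langle g,x^*-x\rangle\le n+3nm\delta+\langle g,x^*-x\rangle,$$

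where the last step is Lemma 7(4). Substituting into (9) proves the lemma. ∎

## 7. Proof of Theorem 1

**The algorithm.** Let $x^1_{ij}=1/n$ and $T=\delta^{-2}$. For $r=1,\dots,T$:

1. Run the auction with $x=x^r$.
2. Compute an allocation $S^r$ by Lemma 8.
3. Compute a coordinatewise estimate $\hat g^r\in[0,1]^{N\times M}$ of the vector $g^r$ in (8).
4. Let $x^{r+1}$ be the Euclidean projection of $x^r+\delta\hat g^r$ onto $X$.

Return the allocation $S$ of largest Nash social welfare among $S^1,\dots,S^T$.

**Approximation ratio.** Lemmas 8 and 9 give, for every $r$,

$$n\ln\mathrm{OPT}\le n\ln\mathrm{NSW}(S^r)+cn+69n^3m\delta+\langle g^r,x^*-x^r\rangle.\tag{10}$$

Projection onto $X$ does not increase the distance to $x^*$, so

$$\|x^{r+1}-x^*\|_2^2\le\|x^r-x^*\|_2^2-2\delta\langle\hat g^r,x^*-x^r\rangle+\delta^2nm .$$

Sum over $r$ and use $\|x^1-x^*\|_2^2\le2m$. This gives

$$\frac1T\sum_{r=1}^T\langle\hat g^r,x^*-x^r\rangle\le\frac m{\delta T}+\frac{nm\delta}2\le2nm\delta .$$

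Since $\|x^*-x^r\|_1\le2m$, replacing $\hat g^r$ by $g^r$ changes each inner product by at most $2m\delta$. So some $r$ has $\langle g^r,x^*-x^r\rangle\le4nm\delta$. By (10) and (1),

$$\ln\frac{\mathrm{OPT}}{\mathrm{NSW}(S)}\le c+73n^2m\delta=c+0.00073<\ln1.8 .$$

**Estimates.** The coefficients of $\Phi_i$ used in a path step are differences of two values of $U_i$, and are computed directly from the oracle. The other estimated quantities are values and partial derivatives of proxies, and the integrals (8). Each is the expectation of a random variable of magnitude $O(m)$ that can be sampled with $O(1)$ value queries. For (8), we also sample $s$ uniformly from $[0,1]$. Irrational numbers such as $\theta_{ij}$ enter only these computations, where polynomially many bits of precision suffice.

As long as all estimates are correct, Proposition 6 and Lemma 7 bound their total number by a polynomial $P$ in the input size. By Hoeffding's inequality, $O(m^2\delta^{-2}\log(2P/\eta))$ fresh samples make each estimate correct with conditional probability at least $1-\eta/P$. So all estimates are correct with probability at least $1-\eta$. If the algorithm exceeds its time bound, we stop it and return an arbitrary allocation.

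**Bit lengths.** We take all estimates to be multiples of $\delta/2$. Levels and prices are powers of $\gamma$ with polynomially bounded exponents. In a rounding step, $\Delta$ can be scaled to an integer vector whose bit length is polynomial in $n$ and $m$. The step multiplies the common denominator of the masses by the absolute value of one entry of this vector. The set $X$ is a product of simplices, so projection onto it takes polynomial time and multiplies a common denominator by at most $n!$. There are polynomially many such operations, so all numbers have polynomial bit length. This completes the proof. ∎

The best possible ratio for submodular valuations therefore lies between $e/(e-1)$ and $1.8$, unless NP has randomized polynomial-time algorithms. Its exact value remains open.
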